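\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\hat}{\widehat}

\title{Sparse regression under design dependence\\ is no harder than signal detection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

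\begin{abstract}
Best subset selection (BSS) tolerates strongly correlated covariates, but it searches through all models. Whether a fast procedure can be as robust has been asked in many forms: for fixed or random design, known or unknown covariance, correct or misspecified models, and testing or estimation. We prove that, up to polynomial changes in the sample size, these are one question. Suppose that an algorithm can tell a strong sparse signal from pure noise with $N$ observations, whenever the covariates are Gaussian and their covariance is given. Using it as a black box, we construct a predictor whose excess risk over the best sparse linear model is $O(N^3\log n/n)$ for every distribution with bounded response. Nothing is assumed about the covariates or the regression function. We also obtain a sharp oracle inequality on every fixed design, and consistent variable selection on Gaussian designs with unknown covariance under a margin condition that involves no eigenvalues. Conversely, each of these tasks yields such a test, and so does crude sure screening. All reductions take polynomial time. The prediction results hold for every cone of coefficient vectors, and the exponent $3$ cannot be lowered below $2$.
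\end{abstract}

\section{Introduction}\label{sec:intro}

Dependence among the covariates is the main obstacle to computation in high-dimensional sparse regression. Suppose that we observe $n$ independent pairs satisfying
\begin{equation}\label{eq:lm}
y_i=x_i^\top\beta^*+\sigma\epsilon_i,\qquad i\in[n],
\end{equation}
where $x_i\in\R^p$, the noise $\epsilon_i\sim\cN(0,1)$ is independent of $x_i$, and the support $\cS^*$ of $\beta^*$ has at most $s$ elements. Write $X\in\R^{n\times p}$ for the design matrix.

With unlimited computing time, dependence does little harm. \citet{GZF20} show that best subset selection (BSS) recovers $\cS^*$ under an identifiability margin condition that ignores collinearity among the spurious variables. Averaging over all subsets gives a prediction oracle inequality with leading constant one and remainder of order $\sigma^2s\log p/n$ on every design \citep{RT11}. Guo, Zhu and Fan also ask how much of this robustness passes to tractable procedures. Their iterative hard thresholding algorithm has to keep about $\kappa^2s$ variables, where $\kappa$ is a restricted condition number. Some loss of this kind is unavoidable when the fitted vector must be sparse, under complexity assumptions \citep{ZWJ14,FKT15,LMW26}.

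For procedures with unrestricted output, each known result belongs to a particular formulation. \citet{KKMR21,KKMR23} study preconditioning for Gaussian designs and give algorithms for structured covariances. \citet{BDT24} and \citet{KKMR24} give evidence that about $s^2$ observations are needed, using Gaussian designs whose covariance is unknown. \citet{CMS25} obtain an $n^{-1/2}$ prediction rate on general fixed designs when the support is random. It is natural to expect the formulation to matter. Knowing the covariance should help, testing should be easier than estimation, and a misspecified model should be harder than a correct one. In classification the last distinction is severe. Linear programming learns noiseless halfspaces under every distribution, yet competing with the best halfspace on noisy data is believed to be intractable \citep{Dan16}.

In this paper we show that, for linear regression over arbitrary designs, none of these distinctions matters beyond polynomial factors. We start from a very weak task, which we call \emph{detection}. The covariates are Gaussian with a given covariance. The response is either independent of them or equal to a sparse linear function of them plus Gaussian noise, and the algorithm returns one bit. Suppose that this can be done for every covariance with $N$ observations, at one signal-to-noise ratio $\eta^{-2}$. We prove three things.

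\begin{enumerate}
\item The detector yields a test that bounds the maximum spurious correlation on \emph{every} design matrix and is valid against \emph{every} response vector (Theorem~\ref{thm:cert}). The reduction hides the response inside the covariance that is handed to the detector.

\item The detector yields oracle inequalities with leading constant one and remainder $N^3/(\eta^2n)$, up to logarithms. They hold for every distribution with bounded response (Theorem~\ref{thm:free}), and for every fixed design and mean vector under Gaussian noise (Theorem~\ref{thm:fixed}). Sparsity may be replaced by group sparsity, low rank or any other constraint that is invariant under scaling.

\item The detector yields variable selection without false discoveries when the covariance is unknown and arbitrary (Theorem~\ref{thm:select}). Conversely, sure screening yields a detector (Theorem~\ref{thm:converse}). Detection, screening, selection and prediction therefore have the same polynomial-time sample complexity, up to polynomials (Corollary~\ref{cor:equiv}).
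\end{enumerate}

The closest earlier results are those of \citet{KL17} and \citet{Vad17}, who show that learning a Boolean class is equivalent to distinguishing its labelings from random ones. The first paper treats the misspecified case and the second the noiseless case, and each assumes a test that already works in the setting where one wants to learn. Theorem~\ref{thm:cert} supplies the passage from a correct Gaussian model to arbitrary data. \citet{HKLM22} reduce misspecified to noiseless learning in great generality, but in exponential time. \citet{NW26} amplify weak tests to strong tests in Gaussian models. Our forecaster combines defensive forecasting \citep{VTS05} with random playouts \citep{CS11,RSS12}. Our use of rotation invariance is in the spirit of \citet{BB19}, and the $\chi^2$ calculation follows the method used by \citet{ITV10}.

We do not determine the common sample complexity of these tasks, and the polynomial running times of our reductions are too large for practical use.

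Section~\ref{sec:cert} passes from detection to certification. Section~\ref{sec:pred} constructs the predictor and bounds its risk. Section~\ref{sec:sel} treats variable selection and states the equivalence. The proofs are in the supplementary material.

\section{From detection to certification}\label{sec:cert}

\subsection{Detection with known covariance}

Throughout, $\cB\subset\R^p$ is a nonempty cone, meaning that $t\beta\in\cB$ whenever $\beta\in\cB$ and $t\ge0$. It need not be convex. The main example is $\cB_{s,p}:=\{\beta\in\R^p:\|\beta\|_0\le s\}$. We write $\|\cdot\|$ for the Euclidean norm, $e_i$ for the standard basis vectors and $C$ for universal constants. Algorithms use exact real arithmetic, may draw Gaussian and uniform variables, and halt within their time bound on every input.

\begin{defn}\label{def:det}
Let $N\ge1$ and $0<\eta\le1$. An \emph{$(N,\eta)$-detector} for $\cB$ receives a positive semidefinite matrix $\Sigma$ and $N$ independent copies of $(x,y)$, where $x\sim\cN(0,\Sigma)$. For every $\Sigma$, it returns $1$ with probability at most $1/3$ under
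\[
H_0:\quad y\sim\cN(0,1+\eta^2)\ \text{ independently of }x,
\]
and with probability at least $2/3$ under every alternative
\[
H_1:\quad y=x^\top\beta+\eta\epsilon,\qquad \beta\in\cB,\quad\beta^\top\Sigma\beta=1,
\]
where $\epsilon\sim\cN(0,1)$ is independent of $x$.
\end{defn}

The response has the same marginal law under both hypotheses. The detector may behave arbitrarily on data of any other kind. We call a procedure \emph{efficient given the detector} if its numbers of calls to the detector and of other operations are polynomial in $n$, $p$ and $N$. A polynomial-time detector thus gives a polynomial-time procedure, and larger budgets such as $p^{o(s)}$ are also preserved up to polynomial factors.

\subsection{Certifying the maximum spurious correlation}

The analysis of BSS rests on the fact that pure noise correlates only weakly with every sparse fit. The largest such correlation, studied by \citet{FSZ18}, is itself the value of a best subset problem. A certifier bounds it without solving that problem.

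\begin{defn}\label{def:cert}
Let $0<\delta\le1/4$ and $T\ge\{2\log(2/\delta)\}^{1/2}$. A \emph{$(T,\delta)$-certifier} for $\cB$ is a randomized algorithm $\mathsf C(X,z)\in\{0,1\}$ such that, for every $n$ and every $X\in\R^{n\times p}$:
\begin{enumerate}
\item[(i)] if $z\sim\cN(0,I_n)$, then $\PP\{\mathsf C(X,z)=1\}\le\delta$;
\item[(ii)] if $z$ is any fixed vector with $\ip z{X\beta}>T\|X\beta\|$ for some $\beta\in\cB$, then $\PP\{\mathsf C(X,z)=1\}\ge1-\delta$.
\end{enumerate}
\end{defn}

The threshold $T$ does not depend on $n$. The vector $z$ in (ii) follows no model, and $X\beta$ may explain an arbitrarily small fraction of it. The detector, in contrast, is guaranteed to work only on a correct model with a strong signal. Algorithm~\ref{alg:cert} bridges this gap. In it, $C_1$ is a sufficiently large universal constant.

\begin{algorithm}[ht]
\caption{Certifier}\label{alg:cert}
\begin{algorithmic}[1]
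\STATE \textbf{Input}: $X\in\R^{n\times p}$, $z\in\R^n$, error level $\delta$, an $(N,\eta)$-detector.
\STATE $d\leftarrow\lceil C_1N^2\log(1/\delta)\rceil$
\STATE Let $W\in\R^{d\times n}$ have first row $z^\top$ and independent $\cN(0,1)$ entries elsewhere.
\STATE $A\leftarrow WX$
\FOR{$\lceil50\log(2/\delta)\rceil$ rounds}
\STATE Draw $H\in\R^{N\times d}$ and $\epsilon\in\R^N$ with independent $\cN(0,1)$ entries.
\STATE Run the detector with covariance $A^\top A$, design $HA$ and responses $He_1+\eta\epsilon$.
\ENDFOR
\STATE \textbf{Output}: $1$ if more than half of the rounds returned $1$, and $0$ otherwise.
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:cert}
For every cone $\cB$, every $(N,\eta)$-detector for $\cB$ and every $0<\delta\le1/4$, Algorithm~\ref{alg:cert} is a $(T,\delta)$-certifier with
\[
T^2=\frac{225Nd}{\eta^2}\le\frac{CN^3\log(1/\delta)}{\eta^2}.
\]
\end{thm}

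The idea is as follows. If $z$ correlates with $X\beta$, then the first coordinate of $A\beta$ dominates the others. The direction of $A\beta$ is then so close to $e_1$ that the synthetic data are nearly a sample from $H_1$. If $z$ is Gaussian noise, then the first row of $W$ is like every other row. The direction $e_1$ is then a uniformly random direction among $d\gg N^2$ dimensions, and $N$ observations cannot reveal a signal in such a direction.

\begin{rem}\label{rem:tolerant}
One factor $N$ pays for the fragility of the detector. Call a detector \emph{$\rho$-tolerant}, for $0<\rho\le1$, if it keeps its power when $x^\top\beta$ in $H_1$ is replaced by any $w\sim\cN(0,1)$ that is jointly Gaussian with $x$ and satisfies $\E(w-x^\top\beta)^2\le\rho^2$. For such a detector the proof gives $T^2=4d/\rho^2$. Then $N^2/\rho^2$ replaces $N^3/\eta^2$ in all the bounds below.
\end{rem}

\section{Prediction}\label{sec:pred}

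A certifier returns one bit and does not point to any coefficient vector. This section turns it into a predictor with excess risk of order $T^2/n$.

\subsection{Algorithm}

We first consider a sequential problem. A design $X\in\R^{m\times p}$ and a current fit $u\in\R^m$ are given. Residuals $r_1,\dots,r_m\in[-1,1]$ are revealed one at a time, and each must be forecast before it is seen. The forecasts will compete with the cone
\[
\cV:=\{X\beta+tu:\beta\in\cB,\ t\in\R\}.
\]
Let $P$ be the orthogonal projection onto $u^\perp$. Set $\mathsf C^+(z)=1$ if $|\ip zu|>T\|u\|$ or $\mathsf C(PX,z)=1$, and $\mathsf C^+(z)=0$ otherwise. For $\mu\in[-1,1]^m$, let $z(\mu)$ have coordinates $\xi_i|g_i|$, where $g_i\sim\cN(0,1)$, $\xi_i\in\{-1,1\}$ has mean $\mu_i$, and all these variables are independent. Define
\[
F(\mu):=\PP\{\mathsf C^+(z(\mu))=1\}.
\]
The function $F$ is affine in each coordinate and can be estimated by simulation. Algorithm~\ref{alg:fore} forecasts in proportion to the slope of $F$. This keeps $F$ from growing, so that the forecast errors continue to look like noise to the certifier.

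\begin{algorithm}[ht]
\caption{Forecaster}\label{alg:fore}
\begin{algorithmic}[1]
\STATE \textbf{Input}: $X\in\R^{m\times p}$, $u\in\R^m$, a $(T,\delta)$-certifier.
\STATE $\mu\leftarrow0\in\R^m$
\FOR{$i=1,\dots,m$}
\STATE Estimate each of $F(\mu+e_i)$ and $F(\mu-e_i)$ by the mean of $m^4$ fresh simulations.
\STATE $\hat\gamma_i\leftarrow$ half the difference of the two estimates
\STATE Forecast $\hat r_i\leftarrow$ the point of $[-1,1]$ nearest to $m\hat\gamma_i/2$.
\STATE Observe $r_i$ and set $\mu_i\leftarrow(r_i-\hat r_i)/2$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Now let $(\omega_i,y_i)_{i\in[n]}$ be independent copies of a pair $(\omega,y)$. We are given covariates $x=x(\omega)\in\R^p$, a baseline $h_0(\omega)$ and a number $B>0$ such that $|y-h_0(\omega)|\le B$ almost surely. The usual case is $\omega=x$ and $h_0=0$; a general baseline is needed only for Theorem~\ref{thm:fixed}. Rescale the response and the baseline so that $B=1/2$.

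The predictor is built in $J:=\lfloor\log_2n\rfloor-1$ stages. Stage $j$ uses a fresh batch of $2^j-1$ observations, a uniform index $I\in[2^j]$ and a random tape, all drawn once. To compute $h_j(\omega)$:
\begin{enumerate}
\item Insert $\omega$ into the batch at position $I$. Let $X$ and $u$ hold the covariates and the values of $h_{j-1}$ at the resulting $m=2^j$ points.
\item Run Algorithm~\ref{alg:fore} on the residuals $r_i=y_i-u_i$ until it forecasts $\hat r_I$. This does not use the response at $\omega$.
\item Let $h_j(\omega)$ be the point of $[h_0(\omega)-B,h_0(\omega)+B]$ nearest to $h_{j-1}(\omega)+\hat r_I$.
\end{enumerate}
The output is $\hat h:=h_J$. We store the values of $h_{j-1}$ on batch $j$. One evaluation of $\hat h$ then takes $O(n^5)$ calls to the certifier, and training takes $O(n^6)$.

\subsection{Risk guarantees}

We begin with the guarantee for Algorithm~\ref{alg:fore}, which holds for every sequence of residuals.

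\begin{prop}\label{prop:regret}
If $\delta\le1/(4m)$, then for every $r\in[-1,1]^m$ and every $v\in\cV$,
\[
\E\|r-\hat r\|^2\le\|r-v\|^2+20T\|v\|+2 .
\]
\end{prop}

A single pass gives a slow rate. Restarting around the current fit shrinks the relevant $\|v\|$ from stage to stage, and this gives our main result.

\begin{thm}\label{thm:free}
Suppose that the cone $\cB$ has an $(N,\eta)$-detector, and let $n\ge2$. The predictor $\hat h$, built from Algorithm~\ref{alg:cert} with $\delta=1/(4n)$, is efficient given the detector. For every distribution with $|y-h_0(\omega)|\le B$,
\begin{equation}\label{eq:free}
\E\{y-\hat h(\omega)\}^2\le\inf_{\beta\in\cB}\E(y-x^\top\beta)^2+\frac{CB^2N^3\log n}{\eta^2n}.
\end{equation}
More generally, with any $(T,1/(4n))$-certifier the remainder is at most $14400B^2T^2/n$.
\end{thm}

The expectation on the left is over the sample, the internal randomness and a new observation.

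\begin{rem}
The covariates need not have any moments, $\beta$ is unbounded, and the regression function need not be linear. The predictor $\hat h$ is nonlinear. This is necessary in such generality even for ordinary linear regression \citep{MVZ21}. The step from certifier to predictor loses only a constant factor. For example, exhaustive search is a certifier for $\cB_{s,p}$ with $T^2=O\{s\log(ep/s)+\log n\}$, and the theorem then returns the usual sparse rate.
\end{rem}

On a fixed design with Gaussian noise, no bound on the response is needed.

\begin{thm}\label{thm:fixed}
Suppose that the cone $\cB$ has an $(N,\eta)$-detector. Let $n\ge2$, and observe $y\sim\cN(f,\sigma^2I_n)$ with $\sigma>0$ known. There is an estimator $\hat f$, efficient given the detector, such that for every $X\in\R^{n\times p}$ and every $f\in\R^n$,
\begin{equation}\label{eq:fixed}
\frac1n\E\|\hat f-f\|^2\le\inf_{\beta\in\cB}\frac1n\|X\beta-f\|^2+\frac{C\sigma^2N^3\log^2n}{\eta^2n}.
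\end{equation}
\end{thm}

\begin{rem}
The exponent of $N$ cannot be smaller than $2$. Take $\cB=\R^p$ and $\eta=1$, and let $\Sigma^+$ be the pseudoinverse of $\Sigma$. The average of $y_iy_jx_i^\top\Sigma^+x_j$ over $i\ne j$ has mean $0$ under $H_0$ and mean $1$ under $H_1$, with variance $O(1/N+p/N^2)$. So $N=O(\sqrt p)$ observations suffice for detection, whereas the minimax risk for a design of rank $p$ is $\sigma^2p/n$. Under the alternatives of Remark~\ref{rem:tolerant} with $\rho=1$, the mean is still at least $1/4$. Hence the exponent $2$ obtained there for tolerant detectors is optimal. For general detectors we leave a gap between $2$ and $3$.
\end{rem}

\section{Variable selection}\label{sec:sel}

\subsection{Model consistency with unknown covariance}

We return to model \eqref{eq:lm}, with $x_i\sim\cN(0,\Sigma)$, $\sigma>0$ known and $p\ge20$. For a generic covariate vector $x$, define the margin of variable $j$ by
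\[
\tau_j:=(\beta_j^*)^2\,\mathrm{Var}(x^{(j)}\mid x^{(k)},\,k\ne j).
\]
This is the part of the signal that the other variables cannot explain. It is the population version of the numerator in the identifiability margin of \citet{GZF20}, evaluated at the model $[p]\setminus\{j\}$. Their margin compares $\cS^*$ only with models of a given size, while $\tau_j$ allows competitors of any size. Both are unaffected by collinearity among spurious variables that are independent of the true ones.

\begin{thm}\label{thm:select}
Suppose that $\cB_{s,p}$ has an $(N,\eta)$-detector, and let $n\ge2$. There is a procedure, efficient given the detector and not using $\Sigma$, whose output $\hat\cS$ satisfies the following for every $\Sigma$ and every $\beta^*\in\cB_{s,p}$. With probability at least $1-1/p$,
\[
\Bigl\{j:\ \min(\tau_j,\sigma^2)\ge\frac{CN^3\log^2n}{\eta^2}\cdot\frac{\sigma^2\log p}{n}\Bigr\}\ \subset\ \hat\cS\ \subset\ \cS^* .
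\]
\end{thm}

In particular, $\hat\cS=\cS^*$ when every active variable meets the bound. Neither the condition number of $\Sigma$ nor the total signal strength appears in it.

\subsection{Sure screening and the equivalence}

Sure screening \citep{FL08} is commonly used as an easy first step before selection. Under arbitrary dependence it is already as hard as the whole problem. Call a procedure a \emph{screener} for $(s,p)$ if it has the following property for every $\Sigma$, $\sigma$ and $\beta^*\in\cB_{s,p}$. Given the data together with $\Sigma$ and $\sigma$, it returns with probability at least $2/3$ a set that contains every $j$ with $\tau_j\ge\sigma^2$ and at most $p/20$ inactive variables.

\begin{thm}\label{thm:converse}
A screener for $(s+1,2p)$ that uses $n$ observations yields, with one call, an $(n,1/(5\sqrt n))$-detector for $\cB_{s,p}$.
\end{thm}

The proof adds artificial variables to the data, a device used for another purpose by \citet{WBS07}. We can now close the cycle.

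\begin{cor}\label{cor:equiv}
Let $M=M(s,p)\ge\log p$ satisfy $M(s+1,2p)\le M(s,p)^{O(1)}$. If one of the following tasks can be performed for all $(s,p)$ in time polynomial in $p$, $M$ and the sample size, then so can all of them.
\begin{enumerate}
\item[(a)] Detection for $\cB_{s,p}$, with $N$ and $1/\eta$ at most $M^{O(1)}$.
\item[(b)] Screening from $M^{O(1)}$ observations.
\item[(c)] Finding $\hat\cS$ with $\{j:\tau_j\ge\sigma^2\}\subset\hat\cS\subset\cS^*$, with probability at least $1-1/p$, from $M^{O(1)}$ observations and without knowing $\Sigma$.
\item[(d)] Attaining $n^{-1}\E\|\hat f-X\beta^*\|^2\le\sigma^2/200$ in model \eqref{eq:lm} on every fixed design, for some sample size $200\le n\le M^{O(1)}$.
\item[(e)] The oracle inequality \eqref{eq:fixed} for $\cB_{s,p}$, with remainder $\sigma^2M^{O(1)}\log^2n/n$.
\item[(f)] The oracle inequality \eqref{eq:free} for $\cB_{s,p}$, with remainder $B^2M^{O(1)}\log n/n$.
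\end{enumerate}
\end{cor}

The choice $M=s\log p$ corresponds to matching BSS up to polynomials. The corollary shows that knowing the covariance saves at most a polynomial in the sample size. It also shows that any efficient estimator with risk $\sigma^2M^{O(1)}n^{-c}$ on all designs, for some $c>0$, can be upgraded to a fast rate. Finally, a superpolynomial lower bound for any one task, even one that uses a misspecified model, holds for all six.

\newpage
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\section{Proof of main theorems}

\subsection{Proof of Theorem \ref{thm:cert}}

For a fixed $A\in\R^{d\times p}$ and a unit vector $w\in\R^d$, let $\psi_A(w)$ be the probability that the detector returns $1$ on covariance $A^\top A$, design $HA$ and responses $Hw+\eta\epsilon$. Here $H$ and $\epsilon$ are as in Algorithm~\ref{alg:cert}, so the rows of $HA$ are independent $\cN(0,A^\top A)$ vectors. For every orthogonal matrix $O$, the matrices $HO$ and $H$ have the same law. Hence
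\begin{equation}\label{eq:rot}
\psi_{OA}(Ow)=\psi_A(w).
\end{equation}

\begin{lem}\label{lem:sphere}
If $d\ge1600N^2$, then for every $A$ the set $U:=\{w:\psi_A(w)>2/5\}$ has uniform measure at most $16\exp\{-d/(640000N^2)\}$ on the unit sphere.
\end{lem}

\begin{proof}
Let $q>0$ be the measure of $U$. Let $Q_w$ be the law of $(H,Hw+\eta\epsilon)$, and let $Q_U$ be its average over $w\in U$. Let $Q_0$ be the law of $H$ together with an independent $\cN(0,(1+\eta^2)I_N)$ vector. Under $Q_0$ the detector receives a sample from $H_0$. The total variation distance between $Q_U$ and $Q_0$ is therefore at least $2/5-1/3=1/15$, and so
\begin{equation}\label{eq:chilow}
\chi^2(Q_U,Q_0)\ge4/15^2>1/60 .
\end{equation}

Put $\alpha:=(1+\eta^2)^{-1/2}$, and let $\phi_k$ be the orthonormal Hermite polynomials. By Mehler's formula, one row $(h,y)$ has likelihood ratio $\sum_{k\ge0}\alpha^k\phi_k(h^\top w)\phi_k(\alpha y)$ under $Q_w$ against $Q_0$. The inner product of two such ratios is $\sum_k\alpha^{2k}\ip w{w'}^k$. Let $w,w'$ be independent and uniform on the sphere, and put $t:=\ip w{w'}$ and $a:=1/(200N)$. Then
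\begin{equation}\label{eq:chiup}
1+\chi^2(Q_U,Q_0)=\E\bigl\{(1-\alpha^2t)^{-N}\mid w,w'\in U\bigr\}
\le(1-a)^{-N}+q^{-2}\,\E\bigl\{(1-|t|)^{-N}1_{\{|t|>a\}}\bigr\}.
\end{equation}
The first term is at most $(1-Na)^{-1}<1+1/120$. The density of $t$ is at most $\{d/(2\pi)\}^{1/2}(1-t^2)^{(d-3)/2}$. Since $(d-3)/2-N\ge d/4$ and $a\ge8N/d$, we have for $a<|t|<1$ that
\[
(1-|t|)^{-N}(1-t^2)^{(d-3)/2}=(1+|t|)^N(1-t^2)^{(d-3)/2-N}\le e^{N|t|-dt^2/4}\le e^{-dt^2/8}.
\]
The last expectation in \eqref{eq:chiup} is thus at most $4\PP\{\cN(0,1)>a\sqrt d/2\}\le2e^{-da^2/8}$. Comparison with \eqref{eq:chilow} gives $q^2\le240e^{-da^2/8}$, which proves the lemma.
\end{proof}

Choose $C_1$ so large that $d\ge1600N^2$ and that both $e^{-d/2}$ and the bound in Lemma~\ref{lem:sphere} are at most $\delta/2$. In particular $T^2\ge d\ge2\log(2/\delta)$.

Given $A$, the rounds of Algorithm~\ref{alg:cert} are independent trials with success probability $\psi_A(e_1)$. By Hoeffding's inequality, the output is $1$ with probability at most $\delta/2$ if $\psi_A(e_1)\le2/5$, and with probability at least $1-\delta/2$ if $\psi_A(e_1)\ge3/5$.

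We first verify (i) of Definition~\ref{def:cert}. If $z\sim\cN(0,I_n)$, then all entries of $W$ are independent standard Gaussians. So $A=WX$ has the same law as $OA$, where $O$ is an independent Haar orthogonal matrix. By \eqref{eq:rot} and Lemma~\ref{lem:sphere},
\[
\PP\{\psi_A(e_1)>2/5\}=\PP\{\psi_A(O^\top e_1)>2/5\}\le\delta/2 .
\]
This proves (i).

For (ii), rescale $\beta$ so that $\|X\beta\|=1$. Then $A\beta=(c,g^\top)^\top$, where $c=\ip z{X\beta}>T$ and $g\sim\cN(0,I_{d-1})$. With probability at least $1-e^{-d/2}$ we have $\|g\|\le2\sqrt d$. Fix such an $A$, and put $\beta':=\beta/\|A\beta\|\in\cB$ and $w:=A\beta'$. The responses $Hw+\eta\epsilon=(HA)\beta'+\eta\epsilon$ follow $H_1$ exactly, so $\psi_A(w)\ge2/3$. The distance from $w$ to $e_1$ is at most the tangent of the angle between them, which gives
\begin{equation}\label{eq:close}
\|w-e_1\|\le\|g\|/c\le2\sqrt d/T .
\end{equation}
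The Kullback--Leibler divergence between $Q_w$ and $Q_{e_1}$ is $N\|w-e_1\|^2/(2\eta^2)$. By Pinsker's inequality,
\[
|\psi_A(w)-\psi_A(e_1)|\le\frac{\sqrt N\|w-e_1\|}{2\eta}\le\frac{\sqrt{Nd}}{\eta T}=\frac1{15}.
\]
Hence $\psi_A(e_1)\ge3/5$, which proves (ii). For a $\rho$-tolerant detector and $T=2\sqrt d/\rho$, the bound \eqref{eq:close} gives $\psi_A(e_1)\ge2/3$ directly, as claimed in Remark~\ref{rem:tolerant}. \qed

\subsection{Proof of Proposition \ref{prop:regret}}

We first record two properties of $F$. Since $z(0)\sim\cN(0,I_m)$,
\begin{equation}\label{eq:F0}
F(0)\le\delta+2e^{-T^2/2}\le2\delta .
\end{equation}
Moreover, for every $\mu\in[-1,1]^m$,
\begin{equation}\label{eq:F1}
F(\mu)<1/2\quad\Longrightarrow\quad\ip\mu v\le5T\|v\|\ \text{ for all }v\in\cV .
\end{equation}
To prove \eqref{eq:F1}, suppose that a unit vector $v\in\cV$ has $\ip\mu v>5T$. The variable $\ip{z(\mu)}v$ has mean greater than $5T\sqrt{2/\pi}$ and variance at most $1$. Since $T\ge1$, Chebyshev's inequality shows that it exceeds $\sqrt2\,T$ with probability at least $3/4$. Write $v=v_1+v_2$, where $v_1=PX\beta$ with $\beta\in\cB$ and $v_2$ is a multiple of $u$. These vectors are orthogonal, so $\|v_1\|+\|v_2\|\le\sqrt2$. On the event above, $\ip{z(\mu)}{v_k}>T\|v_k\|$ for $k=1$ or $k=2$. In either case $\mathsf C^+$ returns $1$ with probability at least $1-\delta\ge3/4$. Thus $F(\mu)\ge9/16$, and \eqref{eq:F1} follows.

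Now let $\mu^{(i)}$ be the state of Algorithm~\ref{alg:fore} after step $i$, and write $\mu:=\mu^{(m)}=(r-\hat r)/2$. Put
\[
\gamma_i:=\tfrac12\{F(\mu^{(i-1)}+e_i)-F(\mu^{(i-1)}-e_i)\},\qquad
Z:=2m\Bigl\{F(0)+\sum_{i=1}^m|\hat\gamma_i-\gamma_i|\Bigr\}.
\]
Given the past, $\hat\gamma_i$ has mean $\gamma_i$ and variance at most $1/(8m^4)$. With \eqref{eq:F0}, this gives $\E Z\le4m\delta+2/\sqrt8\le2$.

Because $F$ is affine in coordinate $i$, we have $F(\mu^{(i)})-F(\mu^{(i-1)})=\gamma_i\mu_i$. Because $\hat r_i$ is the projection of $m\hat\gamma_i/2$ onto an interval containing $r_i$, we have $(m\hat\gamma_i/2-\hat r_i)(r_i-\hat r_i)\le0$. Therefore
\[
\hat r_i(r_i-\hat r_i)\ge m\hat\gamma_i\mu_i\ge m\{F(\mu^{(i)})-F(\mu^{(i-1)})\}-m|\hat\gamma_i-\gamma_i| .
\]
Summing over $i$ yields
\begin{equation}\label{eq:calib}
2\ip{\hat r}{r-\hat r}\ge2mF(\mu)-Z .
\end{equation}
If $F(\mu)\ge1/2$, then \eqref{eq:calib} and $\|r\|^2\le m$ give
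\[
\|r-\hat r\|^2=\|r\|^2-\|\hat r\|^2-2\ip{\hat r}{r-\hat r}\le Z .
\]
If $F(\mu)<1/2$, then \eqref{eq:F1} and \eqref{eq:calib} give
\[
\|r-\hat r\|^2-\|r-v\|^2\le2\ip{r-\hat r}{v-\hat r}=4\ip\mu v-2\ip{\hat r}{r-\hat r}\le20T\|v\|+Z .
\]
In both cases $\|r-\hat r\|^2\le\|r-v\|^2+20T\|v\|+Z$. Taking expectations completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:free}}

Since $\cB$ is a cone, we may rescale so that $B=1/2$. Then $|y-h_j(\omega)|\le1$ for all $j$. The batches use fewer than $2^{J+1}\le n$ observations in total. Fix $\beta\in\cB$ with $\E(y-x^\top\beta)^2<\infty$, and define the deterministic numbers
\[
\cE_j:=\E\{y-h_j(\omega)\}^2-\E(y-x^\top\beta)^2 .
\]
All expectations include the randomness of the fitted functions.

Fix $j\ge1$. Write $m:=2^j$, $r:=y-h_{j-1}(\omega)$ and $D:=x^\top\beta-h_{j-1}(\omega)$. Both $r$ and $D$ are square integrable. After the new observation is inserted at position $I$, the batch is an i.i.d.\ sequence of length $m$ that is independent of $I$ and of $h_{j-1}$. The final projection can only decrease the loss. Hence
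\[
\E\{y-h_j(\omega)\}^2\le\frac1m\sum_{i=1}^m\E(r_i-\hat r_i)^2 .
\]
For a deterministic $\lambda\ge0$, apply Proposition~\ref{prop:regret} conditionally on the batch and on $h_{j-1}$, with $v=\lambda(X\beta-u)\in\cV$. Since $\E\|v\|\le\lambda(m\E D^2)^{1/2}$, we obtain
\begin{equation}\label{eq:stage}
\E\{y-h_j(\omega)\}^2\le\E(r-\lambda D)^2+20T\lambda\Bigl(\frac{\E D^2}m\Bigr)^{1/2}+\frac2m .
\end{equation}

If $\cE_{j-1}\le0$, take $\lambda=0$ to get $\cE_j\le2/m$. Otherwise, the identity $\cE_{j-1}=2\E(rD)-\E D^2$ shows that $\E D^2>0$ and that $\E(rD)\ge(\cE_{j-1}\E D^2)^{1/2}$. Take $\lambda=(\cE_{j-1}/\E D^2)^{1/2}$. Then
\[
\E(r-\lambda D)^2\le\E r^2-\cE_{j-1}=\E(y-x^\top\beta)^2,
\]
and \eqref{eq:stage} gives $\cE_j\le20T(\cE_{j-1}/m)^{1/2}+2/m$.

In both cases the numbers $a_j:=2^j\max(\cE_j,0)$ satisfy $a_j\le20T\sqrt{2a_{j-1}}+2$. Since $a_0\le1/4$ and $T\ge1$, induction gives $a_j\le900T^2$. As $2^J>n/4$, we conclude that $\cE_J\le3600T^2/n$. Undoing the rescaling multiplies this bound by $4B^2$. Theorem~\ref{thm:cert} with $\delta=1/(4n)$ then gives \eqref{eq:free}. \qed

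\subsection{Proof of Theorem \ref{thm:fixed}}

We reduce to Theorem~\ref{thm:free} by sampling rows. Put
\[
\ell:=\lceil\log n\rceil,\qquad L:=6\ell,\qquad\nu:=2(L+1)\sigma^2,\qquad B:=2\sqrt{\nu\ell}.
\]
We first split $y$ into independent copies, using the randomization device of \citet{Nem00}. Draw independent $g_0,\dots,g_L\sim\cN(0,I_n)$, let $\bar g$ be the mean of $g_1,\dots,g_L$, and set
\[
y^{(0)}:=y+\sigma g_0,\qquad y^{(l)}:=y-\sigma g_0+\sqrt{2L}\,\sigma(g_l-\bar g),\quad l\in[L].
\]
These vectors are jointly Gaussian and uncorrelated, hence independent. Their laws are $y^{(0)}\sim\cN(f,2\sigma^2I_n)$ and $y^{(l)}\sim\cN(f,2L\sigma^2I_n)$.

Let $\Pi_i$ be the projection onto $[y^{(0)}_i-B,y^{(0)}_i+B]$. Draw $n\ell$ independent uniform indices from $[n]$. The $l$th time that index $i$ is drawn, attach to it the response $\Pi_i(y_i^{(l)})$. Apply the predictor of Theorem~\ref{thm:free} to this sample, with $\omega=i$, covariates given by row $i$ of $X$, and baseline $h_0(i)=y_i^{(0)}$. Return $\hat f:=(\hat h(i))_{i\in[n]}$. If some index is drawn more than $L$ times, return $y^{(0)}$ instead.

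The last event is independent of $y^{(0)}$, and by Chernoff's bound it has probability at most $n(e/6)^{6\ell}\le n^{-3}$. It therefore contributes at most $\sigma^2$ to $\E\|\hat f-f\|^2$. Outside this event, $\hat f$ equals the estimator $\tilde f$ that has an unlimited supply of independent copies $y^{(l)}$. It remains to bound the risk of $\tilde f$.

Given $y^{(0)}$, the sample used by $\tilde f$ is i.i.d.\ with regression function $\bar f_i:=\E\{\Pi_i(y_i^{(1)})\mid y^{(0)}\}$. For every $\beta\in\cB$, Theorem~\ref{thm:free} gives
\[
\E\|\tilde f-\bar f\|^2\le\E\|X\beta-\bar f\|^2+\Delta,\qquad
\Delta:=\frac{CB^2N^3\log(n\ell)}{\eta^2\ell}.
\]
Next we bound the truncation bias. The difference $y_i^{(1)}-y_i^{(0)}$ is $\cN(0,\nu)$, and a standard Gaussian $G$ satisfies $\E(|G|-t)_+^2\le e^{-t^2/2}$ for $t\ge0$. By Jensen's inequality,
\[
\varepsilon^2:=\E\|\bar f-f\|^2\le n\nu e^{-B^2/(2\nu)}\le\nu/n .
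\]
Let $a:=\|X\beta-f\|$ and $b:=(\E\|\tilde f-f\|^2)^{1/2}$. Minkowski's inequality gives
\[
b\le\{(a+\varepsilon)^2+\Delta\}^{1/2}+\varepsilon\le(a^2+\Delta)^{1/2}+2\varepsilon,
\]
and hence $b^2\le a^2+\Delta+4\varepsilon b$. Each coordinate of $\tilde f$ is within $B$ of that of $y^{(0)}$, so $b\le\sqrt n(B+\sqrt2\sigma)\le2B\sqrt n$. Thus $4\varepsilon b\le16\nu\sqrt\ell$. Since $\nu\le14\ell\sigma^2$, both this term and $\Delta$ are at most $C\sigma^2N^3\log^2n/\eta^2$. Dividing by $n$ gives \eqref{eq:fixed}. \qed

\subsection{Proof of Theorem \ref{thm:select}}

\begin{lem}\label{lem:select}
Let $R\ge1$. Suppose that an estimator satisfies $\E\|\hat f-X\beta\|^2\le R\sigma^2$ in model \eqref{eq:lm}, for every fixed design with $n_0$ rows and every coefficient vector $\beta\in\cB_{s,p}$. Then, from $n_0\lceil16\log p\rceil$ observations with Gaussian design, $O(p\log p)$ calls to it produce a set $\hat\cS$ such that, with probability at least $1-1/p$,
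\[
\{j:n_0\min(\tau_j,\sigma^2)\ge200R\sigma^2\}\subset\hat\cS\subset\cS^* .
\]
\end{lem}

\begin{proof}
Split the data into $k:=\lceil16\log p\rceil$ batches of size $n_0$. In each batch, compute $\hat f$ from the full design. For each $j$, also compute $\hat f_{-j}$ from the design with column $j$ replaced by zero. The batch votes for $j$ if $\|\hat f-\hat f_{-j}\|^2>16R\sigma^2$. Let $\hat\cS$ consist of the variables that receive more than $k/2$ votes.

Consider one batch, and put $f:=X\beta^*$. If $\beta_j^*=0$, then both fits use a correct model. So $\E\|\hat f-\hat f_{-j}\|^2\le4R\sigma^2$, and the batch votes for $j$ with probability at most $1/4$.

Now suppose that $n_0\min(\tau_j,\sigma^2)\ge200R\sigma^2$, which forces $n_0\ge200$. Given the columns other than $j$, the vector $f$ is Gaussian with covariance $\tau_jI$. Condition also on $y$ and on the internal randomness of $\hat f_{-j}$. Then $\hat f_{-j}$ is fixed, while $f$ is Gaussian with covariance $\zeta I$, where
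\[
\zeta:=\frac{\tau_j\sigma^2}{\tau_j+\sigma^2}\ge\frac12\min(\tau_j,\sigma^2).
\]
So $\|\hat f_{-j}-f\|^2$ stochastically dominates $\zeta\chi^2_{n_0}$. By Chebyshev's inequality, it is at least $\zeta n_0/2\ge50R\sigma^2$ with probability at least $1-8/n_0\ge7/8$. By Markov's inequality, $\|\hat f-f\|^2\le8R\sigma^2$ with probability at least $7/8$. Since $\sqrt{50}-\sqrt8>4$, the batch votes for $j$ with probability at least $3/4$.

In either case, Hoeffding's inequality shows that the majority is wrong with probability at most $e^{-k/8}\le p^{-2}$. A union bound over $j$ proves the lemma.
\end{proof}

For the theorem, take $n_0=\lfloor n/k\rfloor$. If $n_0\ge2$, apply Lemma~\ref{lem:select} to the estimator of Theorem~\ref{thm:fixed}, with $R=CN^3\log^2n/\eta^2$. If $n_0<2$, return the empty set; for $C$ large enough, no variable then meets the bound in the theorem. \qed

\subsection{Proof of Theorem \ref{thm:converse}}

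Let $\eta:=1/(5\sqrt n)$. Given $\Sigma$ and $(x_i,y_i)_{i\in[n]}$, append to each $x_i$ an independent vector $w_i\sim\cN(0,I_p)$ of artificial variables. Draw $K$ uniformly from $[p]$, and set $y_i':=y_i+\eta w_{iK}$. Run the screener on the enlarged design and the responses $y_i'$, with covariance $\mathrm{diag}(\Sigma,I_p)$ and noise level $\sigma=\eta$. Return $1$ if its output contains artificial variable $K$ and at most $p/10$ other artificial variables.

Under $H_1$, the new data follow an $(s+1)$-sparse model in dimension $2p$. Artificial variable $K$ has margin $\eta^2=\sigma^2$, and the other artificial variables are inactive. So the test returns $1$ with probability at least $2/3$.

Under $H_0$, let $Q$ be the law of the new data when the responses are replaced by independent variables with the same marginal law. Given $K$, the Kullback--Leibler divergence of the actual law from $Q$ is
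\[
\frac n2\log\Bigl(1+\frac{\eta^2}{1+\eta^2}\Bigr)\le\frac1{50}.
\]
By Pinsker's inequality, the total variation distance is at most $1/10$. Under $Q$ the output of the screener is independent of $K$, so the test returns $1$ with probability at most $(p/10+1)/p\le3/20$. Under $H_0$ it therefore returns $1$ with probability at most $1/4$. \qed

\subsection{Proof of Corollary \ref{cor:equiv}}

Theorem~\ref{thm:fixed} shows that (a) implies (e). Taking $n$ to be a large enough power of $M$ shows that (e) implies (d). Lemma~\ref{lem:select} with $n_0=n$ and $R=n/200$ shows that (d) implies (c). A procedure for (c) is a screener, so (c) implies (b). Theorem~\ref{thm:converse} and the assumption on $M$ show that (b) implies (a).

Theorem~\ref{thm:free} shows that (a) implies (f). For the converse, take $\eta=1$, replace each response by its sign, and apply the predictor of (f) with $B=1$ and $h_0=0$. We may truncate its values to $[-1,1]$. Under $H_1$ we have $\E\{\mathrm{sign}(y)\,x^\top\beta\}=\pi^{-1/2}$, so a multiple of $\beta$ has risk $1-1/\pi<0.69$. With $M^{O(1)}$ observations the predictor has expected risk at most $0.7$. By Markov's inequality, its risk is at most $0.9$ with probability at least $2/9$. Among ten independent runs, one therefore has risk at most $0.9$ with probability at least $0.9$.

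Under $H_0$, every predictor has risk at least $1$. A constant number of fresh observations estimates all ten risks to within $0.04$ with probability at least $0.9$. Returning $1$ when some estimate is below $0.95$ gives a detector, so (f) implies (a). \qed

\end{document}
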